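\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumitem,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\He}{\mathbb{H}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\ve}{\varepsilon}
\newcommand{\stm}{\setminus}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\title{On densities and non-negative kernels in Carnot groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We solve the density problem for Lipschitz rectifiability in Carnot groups, for every homogeneous distance which is Euclidean on the first layer. This covers the Carnot--Carath\'eodory and the Kor\'anyi distances.

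We first show that a Radon measure is $k$-rectifiable if and only if, almost everywhere, it has positive and finite $k$-density and the truncated integrals of the non-negative kernel
$$K(p)=\frac{\|p\|-|\Pi(p)|}{\|p\|^{k+1}}$$
grow more slowly than the logarithm. Here $\Pi$ is the projection onto the first layer. In place of the second condition, it is enough that the measure be almost horizontal along one sequence of scales.

We then show that, for polynomial norms, the only obstruction to the rectifiability of a measure with density is a non-horizontal subgroup among its tangents.

Both results come from a criterion which holds in every complete separable metric space. Its proof does not use Preiss's theorem, and contains that theorem as a special case.
\end{abstract}
\maketitle

\section{Introduction and preliminaries}

It is one of the deepest facts of geometric measure theory that rectifiability can be read off from the masses of small balls. Let $\mu$ be a locally finite Borel measure on a complete separable metric space $(X,d)$. For $s>0$ let $\omega_s=\pi^{s/2}/\Gamma(1+s/2)$ and
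$$\Theta^s_*(\mu,p)=\liminf_{r\to0}\frac{\mu(B(p,r))}{\omega_sr^s},\qquad
\Theta^{*s}(\mu,p)=\limsup_{r\to0}\frac{\mu(B(p,r))}{\omega_sr^s}.$$
We say that $\mu$ \emph{has $s$-density} if these numbers are equal, positive and finite for $\mu$-a.e.\ $p$. For $k\in\N$, we call $\mu$ \emph{$k$-rectifiable} if $\mu\ll\cH^k$ and $\mu$ is carried by countably many Lipschitz images of subsets of $\R^k$. Preiss \cite{Pr} proved that a nonzero measure on $\R^m$ has $s$-density exactly when $s$ is an integer and the measure is $s$-rectifiable.

The proof has three parts, see \cite{DL,M1}. Marstrand \cite{Mar} showed that $s$ is an integer and that at almost every point \emph{some} blow-up is flat. Preiss showed that \emph{all} blow-ups are then flat, and the Marstrand--Mattila criterion turns this into rectifiability. The second part is by far the hardest. It rests on moment computations which are tied to the Euclidean scalar product.

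The \emph{density problem} asks what remains of this theorem in other geometries. It has been studied most in Carnot groups, see \cite{CT,Me2} and the survey \cite{M3}. We identify a Carnot group $\G$ with its stratified Lie algebra $V_1\oplus\dots\oplus V_\iota$. We write $\delta_r$ for the dilations and $\Pi:\G\to V_1$ for the projection, which is a homomorphism. A \emph{homogeneous distance} is a metric $d(p,q)=\|p^{-1}q\|$ with $\|\delta_rp\|=r\|p\|$. The restriction $|\cdot|$ of $\|\cdot\|$ to $V_1$ is always a norm, and $|\Pi(p)|\le\|p\|$; see \cite[Section 2]{JM}. A closed subgroup is \emph{homogeneous} if it is invariant under dilations, and \emph{horizontal} if in addition it lies in $V_1$.

\begin{defn}
A homogeneous distance is \emph{horizontally Euclidean} if the norm $|\cdot|$ on $V_1$ comes from a scalar product.
\end{defn}

The Carnot--Carath\'eodory distance of any left invariant sub-Riemannian structure on $V_1$ has this property. So does the Kor\'anyi distance on the Heisenberg group $\He^n=\R^{2n}\times\R$, for which $\|(x,z)\|=(|x|^4+z^2)^{1/4}$.

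Rectifiable measures have density in every metric space, by a theorem of Kirchheim \cite{Ki}. Much less is known about the converse. For the Kor\'anyi distance, Chousionis and Tyson \cite{CT} proved that $s$ must be an integer. Merlo \cite{Me1,Me2} proved that measures with $(2n+1)$-density in $\He^n$ are rectifiable in the intrinsic sense appropriate to hypersurfaces; see \cite{MMP} for a parabolic analogue. The remaining dimensions in $\He^1$ were treated in \cite{CMT,AM}, and Bate \cite{B2} described the measures with $1$-density in metric spaces. Julia and Merlo \cite{JM} showed that, for the smooth-box distances, sets whose Hausdorff density equals \emph{one} are rectifiable. There are also criteria in terms of tangents \cite{MSS,IMM,AM,B1}, but they all require control of every blow-up. To our knowledge, the second part of Preiss's proof has had no counterpart for $k$-rectifiable measures, $k\ge2$, in any non-abelian Carnot group.

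Density alone cannot suffice: the Haar measure of the center of $\He^n$ has $2$-density and is not $2$-rectifiable. Some horizontality has to be present, and we will measure it with a non-negative kernel. Such kernels were introduced by Chousionis and Li \cite{CL}. Recently Chousionis, Li and Zhang \cite{CLZ} proved that a $1$-Ahlfors regular subset of $\He^1$ lies on a regular curve if the kernel
$$K_4(x,z)=\frac{z^2}{\|(x,z)\|^5}$$
defines an $L^2$-bounded operator on it. The converse is due to F\"assler and Orponen \cite{FO}; see also \cite{Z}. The idea of \cite{CLZ} is that there is no cancellation to lose, so a single test of the operator on an indicator function controls the non-horizontality of the set at all smaller scales.

Our starting point is that $K_4$ measures how far $\Pi$ is from being an isometry. On any Carnot group, let
$$K(p)=\frac{\|p\|-|\Pi(p)|}{\|p\|^{s+1}}\ge0,\qquad
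T_\ve\mu(p)=\int_{\ve<d(p,q)\le1}K(p^{-1}q)\,d\mu(q).$$
For the Kor\'anyi distance $\|p\|^4-|\Pi(p)|^4=z^2$, so $K_4/4\le K\le K_4$ when $s=1$. More generally, for a $1$-Lipschitz map $f:X\to\R^m$ we set
\begin{align*}
N_f(p,q)&=d(p,q)-|f(p)-f(q)|\ge0,\\
\cE_f(p,r)&=\frac1{r\,\mu(B(p,r))^2}\iint_{B(p,r)\times B(p,r)}N_f\,d\mu\,d\mu.
\end{align*}
Our first theorem characterizes the rectifiable measures of a Carnot group by densities.

\begin{thm}\label{main}
Let $\G$ be a Carnot group with a horizontally Euclidean distance and let $s>0$. There exists $\eta_0>0$, depending only on $s$ and $\dim V_1$, such that the following are equivalent for every nonzero Radon measure $\mu$ on $\G$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $s$ is an integer and $\mu$ is $s$-rectifiable.
\item $\mu$ has $s$-density, and $T_\ve\mu(p)=o(\log(1/\ve))$ as $\ve\to0$ for $\mu$-a.e.\ $p$.
\item For $\mu$-a.e.\ $p$,
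$$0<\Theta^{*s}(\mu,p)<(1+\eta_0)\Theta^s_*(\mu,p)<\infty
\quad\text{and}\quad\liminf_{r\to0}\cE_\Pi(p,r)<\eta_0.$$
\end{enumerate}
\end{thm}

The density assumption cannot be removed either, since $K(p^{-1}q)$ vanishes identically on a four-corner Cantor set placed in a horizontal subgroup of $\He^2$.

The main point of Theorem \ref{main} is the lower limit in (iii). If $N_\Pi$ is negligible at \emph{all} small scales, then $\Pi$ is almost isometric on pieces of $\mu$ and one can apply Preiss's theorem to their images; this is the route taken in \cite{JM}. In (iii), horizontality is known only along a sequence of scales, which may be arbitrarily sparse and may depend on the point. The passage from some scales to all scales is what makes the next result possible. A \emph{tangent measure} of $\mu$ at $p$ will mean a weak limit of $r_i^{-s}\mu(p\,\delta_{r_i}(\cdot))$ with $r_i\to0$. We say that a subgroup is \emph{tangent} to $\mu$ at $p$ if one of its Haar measures is a tangent measure.

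\begin{thm}\label{dich}
Let $\G$ be a Carnot group with a horizontally Euclidean distance such that some power of $\|\cdot\|$ is a polynomial, for instance $\He^n$ with the Kor\'anyi distance. Let $k\in\N$ and let $\mu$ have $k$-density. Then there is a Borel set $R$ such that $\mu|_R$ is $k$-rectifiable, while at $\mu$-a.e.\ $p\notin R$ some non-horizontal homogeneous subgroup is tangent to $\mu$ and no tangent measure is supported in a horizontal subgroup.

In particular, $\mu$ is $k$-rectifiable if and only if at $\mu$-a.e.\ point no non-horizontal homogeneous subgroup is tangent to $\mu$.
\end{thm}

We prove Theorem \ref{dich} in Section \ref{sec:dich}. We do not decide whether the part of $\mu$ outside $R$ is rectifiable in some intrinsic sense, which is a separate question. We also do not treat non-Euclidean norms on $V_1$.

The group structure plays no role in the main implication of Theorem \ref{main}. It is a special case of the following result, and both are proved in Section \ref{sec:main}.

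\begin{thm}\label{metric}
For $s>0$ and $m\in\N$ there exists $\eta_0>0$ with the following property. Let $\mu$ be a nonzero locally finite Borel measure on a complete separable metric space $X$. Suppose that for $\mu$-a.e.\ $p$,
$$0<\Theta^{*s}(\mu,p)<(1+\eta_0)\Theta^s_*(\mu,p)<\infty
\quad\text{and}\quad\liminf_{r\to0}\,\inf_f\cE_f(p,r)<\eta_0,$$
where $f$ ranges over the $1$-Lipschitz maps $X\to\R^m$. Then $s$ is an integer and $\mu$ is $s$-rectifiable.
\end{thm}

For $X=\R^m$ one can take $f$ to be the identity, and Theorem \ref{metric} becomes Preiss's theorem. Of the three parts of the Euclidean proof, we use only the first.

Let us describe the argument. Suppose for simplicity that $\mu(B(p,r))=\omega_kr^k$ for all $p\in\supp\mu$ and $r>0$, and that $f:X\to\R^k$ is $1$-Lipschitz. Let $h_t(r)=(4\pi t)^{-k/2}e^{-r^2/4t}$, and let $1+u$ be the heat extension of $f_\#\mu$. Then for $p\in\supp\mu$,
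$$u(f(p),t)=\int\big[h_t(|f(p)-f(q)|)-h_t(d(p,q))\big]\,d\mu(q).$$
The kernel in brackets is non-negative. Its integral against $dt/t$ is a multiple of $|f(p)-f(q)|^{-k}-d(p,q)^{-k}$, so it is a single-scale version of $K$. As in \cite{CLZ}, positivity means that one small value of $u$ controls the smaller scales as well. We use this to show that the image of $f$ has no visible holes where $u$ is small, so that $u$ is almost non-negative there. The minimum principle for the heat equation then carries this information from one scale down to scale zero.

Several ingredients are classical. Gaussian integrals against uniform measures go back to \cite{Pr}; see also the recent preprint \cite{Pi}. Comparing the mass of a set with the size of its projection is an idea of Marstrand and Mattila, see \cite[Chapter 16]{M1}. The analyticity argument in Section \ref{sec:dich} is that of Kirchheim and Preiss \cite{KP}, as adapted in \cite{CT}.

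Throughout, $B(p,r)$ is the closed ball, $U(p,r)$ is the open ball, and $\cL$ is Lebesgue measure on $\R^k$. If $0<\Theta_*^s\le\Theta^{*s}<\infty$ a.e., then $\mu$ is asymptotically doubling and the Lebesgue differentiation theorem holds for it \cite[2.8.17, 2.9.8]{Fe}. We use this without further comment.

\section{A lower mass bound which makes weak convergence strong}\label{sec:heat}

This section takes place in $\R^k$. Its goal is the following proposition.

\begin{prop}\label{strong}
Let $U\subset\R^k$ be an open ball and $r_0>0$. Let $\sigma_j$ be Radon measures with $\sup_j\sigma_j(\R^k)<\infty$, and let $A_j\subset\R^k$ be compact sets. Assume that
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\sigma_j(B(y,r))\ge\omega_kr^k$ for all $y\in A_j$ and $0<r\le r_0$,
\item $\sigma_j(U\stm A_j)\to0$,
\item $\sigma_j\to\cL$ weakly in $U$.
\end{enumerate}
Then $|\sigma_j-\cL|(D)\to0$ for every closed ball $D\subset U$.
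\end{prop}

We begin with a well known fact.

\begin{lem}\label{top}
Let $\sigma$ be a Radon measure on $\R^k$, $y_0\in\supp\sigma$ and $0<R\le\infty$. Suppose that $\sigma(B(y,r))=\omega_kr^k$ for all $y\in\supp\sigma\cap U(y_0,R)$ and $0<r<R$. Then $\sigma=\cL$ on $U(y_0,R)$.
\end{lem}

\begin{proof}
The derivative of $\sigma$ with respect to $\cL$ is $1$ at every point of $\supp\sigma\cap U(y_0,R)$. Hence $\sigma\le\cL$ on $U(y_0,R)$, see \cite[Lemma 2.13]{M1}. The two measures give the same mass to $B(y_0,r)$ for every $r<R$, so they agree.
\end{proof}

For a finite measure $\sigma$ let $P_t\sigma(x)=\int h_t(|x-y|)\,d\sigma(y)$, and define $P_t$ on bounded functions in the same way. Put
$$u(x,t)=P_t\sigma(x)-1,\qquad e(x,r)=\sigma(B(x,r))-\omega_kr^k.$$
Then $\partial_tu=\Delta u$. Since $P_t1=1$, Fubini's theorem gives
\begin{equation}\label{layer}
u(x,t)=\int_0^\infty e(x,r)\,\frac r{2t}h_t(r)\,dr.
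\end{equation}
Differentiating in $t$, we also get
\begin{equation}\label{lap}
\Delta u(x,1)=\int_0^\infty e(x,r)\,\frac r2h_1(r)\Big(\frac{r^2}4-\frac{k+2}2\Big)\,dr.
\end{equation}
The next lemma is where positivity is used.

\begin{lem}\label{key}
For every $\theta\in(0,1)$ there exists $\rho=\rho(k,\theta)\in(0,1)$ such that the following holds with $\kappa=\rho^{k+3}$ and
$$u^*(x,t):=\max\{|u(y,t)|:y\in B(x,\rho\sqrt t)\}.$$
Let $\sigma$ be a finite Radon measure, $A\subset\R^k$ a closed set, $x\in\R^k$ and $t>0$. Assume that
\begin{enumerate}[label=\textup{(\arabic*)}]
\item $e(y,r)\ge0$ for all $y\in A$ and $0<r\le\sqrt{t/\rho}$,
\item $\sigma(B(x,r))\le\theta^{-1}r^k$ for all $r\ge\sqrt t$, and $\sigma(B(x,\sqrt t)\stm A)\le\kappa t^{k/2}$,
\item $\dist(x,A)\le\rho\sqrt t$ and $u^*(x,t)\le\kappa$.
\end{enumerate}
Then
$$\dist(x,A)<\rho\sqrt t\qquad\text{and}\qquad u(x,t)\ge u^*(x,t)-\theta\kappa.$$
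\end{lem}

\begin{proof}
After translating and rescaling we may take $x=0$ and $t=1$. Suppose that the lemma fails for some $\theta$. Then there are $\rho_j\to0$ and $\sigma_j,A_j$ which satisfy (1)--(3) but not the conclusion. We write $\kappa_j,u_j,e_j$ for the associated objects, and we pass to subsequences without relabeling. Implicit constants are independent of $j$.

Let $v_j(y)=\kappa_j^{-1}u_j(\rho_jy,1)$. By (2), the derivatives of $u_j(\cdot,1)$ of order $k+4$ are uniformly bounded on $B(0,1)$. Hence those of $v_j$ are $O(\rho_j^{k+4}/\kappa_j)=O(\rho_j)$ on $B(0,1/\rho_j)$. The difference between $v_j$ and its Taylor polynomial of degree $k+3$ at $0$ therefore tends to zero in $C^2_{\rm loc}(\R^k)$. By (3) we have $|v_j|\le1$ on $B(0,1)$, so these polynomials have bounded coefficients. Thus we may assume that
\begin{equation}\label{conv}
v_j\to v\quad\text{in }C^2_{\rm loc}(\R^k)
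\end{equation}
for some polynomial $v$.

For $y\in A_j\cap B(0,1)$ let
$$I_j(y)=\int_0^{\rho_j^{-1/2}}e_j(y,r)\,\frac r2h_1(r)\,dr.$$
The integrand is non-negative by (1). By (2) we have $|e_j(y,r)|\lesssim r^k$ for $r\ge1$. So the range $r>\rho_j^{-1/2}$ contributes $o(\kappa_j)$ to \eqref{layer} at $t=1$ and to \eqref{lap}, uniformly in $y$. It follows that
\begin{equation}\label{three}
\begin{gathered}
u_j(y,1)=I_j(y)+o(\kappa_j),\qquad
|\Delta u_j(y,1)|\lesssim\rho_j^{-1}I_j(y)+o(\kappa_j),\\
\int_0^1|e_j(y,r)|\,r\,dr\lesssim I_j(y).
\end{gathered}
\end{equation}

Now set $\tilde A_j=\rho_j^{-1}A_j$ and $\tilde\sigma_j(\cdot)=\rho_j^{-k}\sigma_j(\rho_j\,\cdot)$. Let $\tilde A$ be the set of all $y$ with $\dist(y,\tilde A_j)\to0$ along the current subsequence. By (3) we may assume that $\tilde A\ne\emptyset$. Take $y\in\tilde A$ and $y_j\in\tilde A_j$ with $y_j\to y$. The first relation in \eqref{three} shows that $\kappa_j^{-1}I_j(\rho_jy_j)\to v(y)$. The second one then gives
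$$|\Delta v_j(y_j)|=\rho_j^2\kappa_j^{-1}|\Delta u_j(\rho_jy_j,1)|\to0.$$
Therefore
\begin{equation}\label{harm}
v(y)\ge0\quad\text{and}\quad\Delta v(y)=0\qquad\text{for all }y\in\tilde A.
\end{equation}
The third relation gives
$$\int_0^{1/\rho_j}\big|\tilde\sigma_j(B(y_j,r))-\omega_kr^k\big|\,r\,dr
\lesssim\rho_j^{-k-2}I_j(\rho_jy_j)=O(\rho_j).$$
Since the mass of a ball is monotone in its radius, $\tilde\sigma_j(B(y_j,r))\to\omega_kr^k$ for every $r>0$.

In particular the $\tilde\sigma_j$ are locally uniformly bounded, and we may assume that they converge weakly to a measure $\tilde\sigma$. The preceding paragraph applies to this last subsequence as well. So $\tilde\sigma\neq0$, and $\tilde\sigma(B(y,r))=\omega_kr^k$ for all $y\in\tilde A$ and $r>0$. By (2),
$$\tilde\sigma_j\big(B(0,1/\rho_j)\stm\tilde A_j\big)\le\rho_j^{-k}\kappa_j=\rho_j^3\to0,$$
and hence $\supp\tilde\sigma\subset\tilde A$. Lemma \ref{top} now shows that $\tilde\sigma=\cL$, so $\tilde A=\R^k$.

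By \eqref{harm}, $v$ is a non-negative harmonic function on $\R^k$, and so it is constant. From \eqref{conv} we get $v_j(0)-\max_{B(0,1)}|v_j|\to0$. Also $\rho_j^{-1}\dist(0,A_j)\to0$, because $0\in\tilde A$. Both conclusions thus hold for large $j$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{strong}]
We first show that
\begin{equation}\label{holes}
\cL(D\stm A_j)\to0.
\end{equation}
Implicit constants may depend on $k$, $D$ and $\sup_j\sigma_j(\R^k)$. Fix $\theta\in(0,1)$ and let $\rho,\kappa$ be given by Lemma \ref{key}. Let $Z_j$ be the closed set of all $z\in D$ such that
$$\sigma_j(B(z,2r))\le\theta^{-1}r^k\quad\text{and}\quad
\sigma_j\big(B(z,2r)\cap(U\stm A_j)\big)\le\kappa r^k\qquad\text{for all }r>0.$$
By the Hardy--Littlewood maximal inequality and (b), for large $j$,
\begin{equation}\label{HL}
\cL(D\stm Z_j)\lesssim\theta+\kappa^{-1}\sigma_j(U\stm A_j)\lesssim\theta.
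\end{equation}

Choose $t_0>0$ so small that $\sqrt{t_0/\rho}\le r_0$, the closed $2\sqrt{t_0}$-neighborhood of $D$ lies in $U$, and
\begin{equation}\label{t0}
\|P_{t_0}\chi_D-\chi_D\|_{L^1}\le\theta,\qquad
\limsup_{j\to\infty}\,\sup_{x\in D}u_j^*(x,t_0)<\theta\kappa.
\end{equation}
To see that the last requirement can be met, take $\psi\in C_c(U)$ with $0\le\psi\le1$ and $\psi=1$ near $D$. On a fixed neighborhood of $D$ we have $P_t\psi\to1$ and $P_t((1-\psi)\sigma_j)\to0$ as $t\to0$, uniformly in the point and in $j$. For fixed $t$, (c) implies that $P_t(\psi\sigma_j)\to P_t\psi$ locally uniformly.

By (b) and (c), $\sup_{x\in D}\dist(x,A_j)\to0$. Hence, for all large $j$, we have \eqref{HL} and
\begin{equation}\label{start}
\dist(x,A_j)<\rho\sqrt{t_0}\quad\text{and}\quad u_j^*(x,t_0)<\theta\kappa\qquad\text{for all }x\in D.
\end{equation}
Fix such a $j$ and drop it from the notation. The set
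$$\Omega=\big\{(x,t)\in\R^k\times(0,t_0]:\ \dist(x,Z)<\sqrt t,\ \ \dist(x,A)<\rho\sqrt t,\ \ u^*(x,t)<\kappa\big\}$$
is bounded and relatively open in $\R^k\times(0,t_0]$. Let $\overline\Omega$ be its relative closure.

Lemma \ref{key} applies at every $(x,t)\in\overline\Omega$. Indeed, (1) follows from (a), and (3) holds by continuity. For (2), take $z\in Z$ with $|x-z|\le\sqrt t$. Then $B(x,r)\subset B(z,2r)$ for $r\ge\sqrt t$, and $B(x,\sqrt t)\subset U$. We conclude that
\begin{equation}\label{onOmega}
\dist(x,A)<\rho\sqrt t\quad\text{and}\quad
\frac{u(x,t)}\kappa+\theta\ge\frac{u^*(x,t)}\kappa\ge0\qquad\text{on }\overline\Omega.
\end{equation}

Let $c_0=\int_{B(0,1)}h_1(|y|)\,dy$, so that $P_t\chi_{Z^c}(x)\ge c_0$ whenever $\dist(x,Z)\ge\sqrt t$. Take $\varphi\in C_c(\R^k\stm A)$ with $0\le\varphi\le1$, and consider the solution of the heat equation
$$W(x,t)=\frac{u(x,t)}\kappa+\theta+\frac1{c_0}P_t\chi_{Z^c}(x)-P_t\varphi(x).$$
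By \eqref{onOmega}, at a point of $\overline\Omega\stm\Omega$ either $u^*(x,t)=\kappa$ or $\dist(x,Z)=\sqrt t$. In both cases $W(x,t)\ge1-P_t\varphi(x)\ge0$. Moreover, $P_t\varphi\to\varphi$ uniformly as $t\to0$, and $\varphi$ vanishes near $A$. So $W\ge-o(1)$ on $\overline\Omega$ as $t\to0$, uniformly in $x$.

It follows that $W\ge0$ in $\Omega$. Otherwise, for small $\lambda>0$, the function $W+\lambda t$ would attain a negative minimum over $\overline\Omega$ at a point of $\Omega$. At that point $\lambda=(\partial_t-\Delta)(W+\lambda t)\le0$, which is absurd.

Letting $\varphi$ increase to $\chi_{A^c}$ and using \eqref{start}, we obtain
$$P_{t_0}\chi_{A^c}(x)\le2\theta+\frac1{c_0}P_{t_0}\chi_{Z^c}(x)$$
for all $x\in D$ with $\dist(x,Z)<\sqrt{t_0}$. For the other $x\in D$ this is trivial, because the right hand side is at least $1$. We integrate over $D$ and use the symmetry of $P_{t_0}$, together with \eqref{t0} and \eqref{HL}:
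$$\cL(D\stm A)\le\theta+2\theta\cL(D)+\frac1{c_0}\big(\cL(D\stm Z)+\theta\big)\lesssim\theta.$$
This proves \eqref{holes}.

Finally, (a) and the differentiation of measures give $\sigma_j\ge\cL|_{A_j}$, and (c) gives $\sigma_j(D)\to\cL(D)$. Hence
$$|\sigma_j-\cL|(D)\le\big(\sigma_j(D)-\cL(D\cap A_j)\big)+\cL(D\stm A_j)\to0.\qedhere$$
\end{proof}

\begin{remark}
It matters that the integrand in \eqref{layer} is non-negative on $A$, and not only the integral. Give mass $j^{-k}$ to each point of $j^{-1}\mathbb Z^k$. These measures are singular and converge weakly to $\cL$, although $u\ge0$ on their supports by Poisson summation.
\end{remark}

\section{A non-negative kernel which detects bi-Lipschitz pieces}\label{sec:pieces}

We now apply Proposition \ref{strong} to images of measures on metric spaces.

\begin{defn}
Fix $s>0$ and $m\in\N$, and let $\eta\in(0,1]$. Let $\mu$ be a Borel measure on a complete separable metric space $X$, let $E\subset X$ be compact, let $p_0\in E$, and let $f:X\to\R^m$ be $1$-Lipschitz with $f(p_0)=0$. We call $(X,\mu,E,p_0,f)$ \emph{$\eta$-admissible} if
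\begin{enumerate}[label=(A\arabic*)]
\item $\omega_sr^s\le\mu(B(p,r))\le(1+\eta)\omega_sr^s$ for all $p\in E$ and $0<r\le1$,
\item $\mu(B(p_0,1)\stm E)\le\eta$,
\item $\iint_{B(p_0,1)\times B(p_0,1)}N_f\,d\mu\,d\mu\le\eta$.
\end{enumerate}
\end{defn}

\begin{lem}\label{limit}
Let $(X_j,\mu_j,E_j,p_j,f_j)$ be $\eta_j$-admissible, with $\eta_j\to0$. Put $E_j'=E_j\cap B(p_j,1/2)$, and suppose that the measures $\sigma_j=(f_j)_\#(\mu_j|_{B(p_j,1/2)})$ converge weakly to $\sigma$. Then:
\begin{enumerate}[label=\textup{(\arabic*)}]
\item $a_j:=\max_{E_j'\times E_j'}N_{f_j}\to0$;
\item every $x\in\supp\sigma$ is the limit of points $f_j(q_j)$ with $q_j\in E_j'$ and $d(q_j,p_j)\to|x|$;
\item $0\in\supp\sigma$, and $\sigma(B(x,r))=\omega_sr^s$ for all $x\in\supp\sigma\cap U(0,1/4)$ and $0<r<1/4$.
\end{enumerate}
\end{lem}

\begin{proof}
The function $N_{f_j}$ is non-negative and $2$-Lipschitz in each variable, and $a_j\le1$. If the maximum is attained at $(p,q)$, then $N_{f_j}\ge a_j/2$ on $B(p,a_j/8)\times B(q,a_j/8)$. So (A1) and (A3) give $a_j^{2s+1}\lesssim\eta_j$, which proves (1). Part (2) follows from (A2) and (1).

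Let $x,r$ be as in (3) and $q_j$ as in (2). For large $j$ we have $B(q_j,r)\subset B(p_j,1/2)$, and so
$$\mu_j(B(q_j,r))\le\sigma_j\big(B(f_j(q_j),r)\big)\le\mu_j(B(q_j,r+a_j))+\eta_j.$$
Both sides tend to $\omega_sr^s$. As this holds for every $r<1/4$, we get $\sigma(B(x,r))=\omega_sr^s$. The same argument with $q_j=p_j$ shows that $0\in\supp\sigma$.
\end{proof}

We first treat the case in which the target has the same dimension as the measure.

\begin{prop}\label{epsreg}
Let $s=m=k\in\N$. For every $\theta\in(0,1)$ there exists $\eta=\eta(k,\theta)>0$ such that, if $(X,\mu,E,p_0,f)$ is $\eta$-admissible, then there is a compact set $F\subset E\cap B(p_0,1/20)$ with
$$\mu(B(p_0,1/20)\stm F)\le\theta\qquad\text{and}\qquad|f(p)-f(q)|\ge(1-\theta)d(p,q)\quad\text{for all }p,q\in F.$$
\end{prop}

\begin{proof}
Suppose that there are counterexamples with $\eta_j\to0$. After passing to a subsequence we are in the situation of Lemma \ref{limit}. By Lemma \ref{top}, $\sigma=\cL$ on $U(0,1/4)$. We apply Proposition \ref{strong} with
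$$U=U(0,1/5),\qquad A_j=f_j\big(E_j\cap B(p_j,1/4)\big),\qquad r_0=1/4.$$
Condition (a) follows from (A1), since $f_j$ is $1$-Lipschitz. For large $j$, every $q\in E_j'$ with $f_j(q)\in U$ satisfies $d(q,p_j)\le1/5+a_j\le1/4$. Hence $\sigma_j(U\stm A_j)\le\eta_j$, which gives (b). We conclude that the measures $\tau_j:=|\sigma_j-\cL|\big|_{B(0,1/6)}$ have total mass tending to zero.

Let $Y_j$ be the closed set of all $y\in\R^k$ such that $\tau_j(B(y,r))\le\omega_k(\theta r/4)^k$ for every $r>0$. By the maximal inequality,
$$\sigma_j(B(0,1/6)\stm Y_j)\le\cL(\R^k\stm Y_j)+\tau_j(\R^k)\to0.$$
So the compact sets $F_j=E_j\cap B(p_j,1/20)\cap f_j^{-1}(Y_j)$ satisfy $\mu_j(B(p_j,1/20)\stm F_j)\to0$.

Let $p,q\in F_j$, put $\ell=d(p,q)\le1/10$, and suppose that $|f_j(p)-f_j(q)|<(1-\theta)\ell$. The balls $B(p,(1-2\theta/3)\ell)$ and $B(q,\theta\ell/3)$ are disjoint and lie in $B(p_j,1/2)$. Both are mapped by $f_j$ into
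$$B':=B\big(f_j(p),(1-2\theta/3)\ell\big)\subset B(0,1/6).$$
By (A1), $\sigma_j(B')\ge\cL(B')+\omega_k(\theta\ell/3)^k$. This is impossible, because $f_j(p)\in Y_j$. Thus $F_j$ has the required properties for large $j$, a contradiction.
\end{proof}

To pass to arbitrary $m$ we use Marstrand's theorem \cite{Mar} in the following form, see \cite[Chapter 14]{M1} or \cite{DL}. \emph{If a nonzero Radon measure on $\R^m$ has $s$-density, then $s$ is an integer $k$, and at almost every point some tangent measure is a multiple of $\cH^k|_V$ for a $k$-dimensional subspace $V$.}

\begin{prop}\label{piece}
For $s>0$ and $m\in\N$ there exists $\eta>0$ such that, if $(X,\mu,E,p_0,f)$ is $\eta$-admissible, then $s$ is an integer and $E$ contains a compact set of measure at least $\eta$ which is $2$-bi-Lipschitz equivalent to a subset of $\R^s$.
\end{prop}

\begin{proof}
Suppose again that there are counterexamples with $\eta_j\to0$, and apply Lemma \ref{limit} to a subsequence. The measure $\sigma|_{U(0,1/8)}$ is nonzero and has $s$-density. By Marstrand's theorem $s=k\in\N$, and there are $x\in\supp\sigma\cap U(0,1/8)$ and a $k$-dimensional subspace $V$ such that
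$$\liminf_{r\to0}\beta(r)=0,\qquad\text{where }\ \beta(r)=r^{-k-1}\int_{B(x,2r)}\dist(y-x,V)\,d\sigma(y).$$
Let $\eta_*$ be given by Proposition \ref{epsreg} for $\theta=\frac12\min\{1,\omega_k20^{-k}\}$. Fix $r<1/8$ with $2\omega_k\beta(r)<\eta_*$.

Choose $q_j$ as in Lemma \ref{limit}(2). Let $g_j$ be the composition of $f_j-f_j(q_j)$ with the orthogonal projection onto $V\cong\R^k$. Then $g_j$ is $1$-Lipschitz and
$$N_{g_j}(p,q)\le N_{f_j}(p,q)+\dist(f_j(p)-x,V)+\dist(f_j(q)-x,V).$$
For large $j$ the ball $B(q_j,r)$ lies in $B(p_j,1/2)$ and is mapped by $f_j$ into $B(x,2r)$. Therefore
$$\limsup_{j\to\infty}\ r^{-2k-1}\iint_{B(q_j,r)\times B(q_j,r)}N_{g_j}\,d\mu_j\,d\mu_j\le2\omega_k\beta(r)<\eta_*.$$
So, once the metric is divided by $r$, the tuple $(X_j,r^{-k}\mu_j,E_j,q_j,g_j/r)$ is $\eta_*$-admissible for large $j$. Proposition \ref{epsreg} gives a compact subset of $E_j$ on which $g_j$ is $2$-bi-Lipschitz and whose $\mu_j$-measure is at least $\frac12\omega_k(r/20)^k$. This exceeds $\eta_j$ for large $j$, a contradiction.
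\end{proof}

\section{A density characterization of rectifiability}\label{sec:main}

\begin{proof}[Proof of Theorem \ref{metric}]
Let $\eta\le1$ be given by Proposition \ref{piece}, and put $\eta_0=\eta/(1+4\omega_s^2)$. Let $S$ be a Borel set with $\mu(S)>0$. Almost all of $X$ is covered by the closed sets
$$\{p:\ \lambda\omega_sr^s\le\mu(B(p,r))\le(1+\eta)\lambda\omega_sr^s\ \text{ for }0<r<r_1\},$$
where $\lambda$ and $r_1$ are positive rationals. So one of them contains a compact set $E\subset S$ of positive measure.

Choose a density point $p_0\in E$ of $E$ at which the hypotheses hold. There are arbitrarily small $r$, and $1$-Lipschitz maps $f$ depending on $r$, such that $\cE_f(p_0,r)<\eta_0$. Replace $d$, $\mu$ and $f$ by $d/r$, $\mu/(\lambda r^s)$ and $(f-f(p_0))/r$. If $r$ is small enough, the resulting tuple is $\eta$-admissible. By Proposition \ref{piece}, $s$ is an integer and $S$ contains a compact set of positive measure which is a Lipschitz image of a subset of $\R^s$.

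Since $S$ was arbitrary and $\mu$ is $\sigma$-finite, countably many such images carry $\mu$. Finally, $\mu\ll\cH^s$ because the upper density is finite almost everywhere.
\end{proof}

\begin{remark}
Preiss's theorem is false in Hilbert space, which contains an isometric copy of $(\R,|\cdot|^{1/2})$. Theorem \ref{metric}, applied to orthogonal projections, shows what survives there. A measure with $k$-density is $k$-rectifiable as soon as
$$\liminf_{r\to0}\,\inf_V\,r^{-k-1}\int_{B(p,r)}\dist(q,V)\,d\mu(q)=0$$
almost everywhere, where $V$ ranges over the affine $k$-planes.
\end{remark}

\begin{proof}[Proof of Theorem \ref{main}]
Since $\Pi$ is a $1$-Lipschitz map into the Euclidean space $V_1$, the implication (iii)$\Rightarrow$(i) is contained in Theorem \ref{metric}. We write $N=N_\Pi$ and $\cE=\cE_\Pi$.

(i)$\Rightarrow$(ii). Write $s=k$. By \cite{Ki}, $\mu$ is carried by countably many sets $F=g(C)$, where $C\subset\R^k$ is compact and $g$ is bi-Lipschitz, and $\cH^k|_F$ has density $1$ almost everywhere. Moreover, $\mu(B(p,r)\stm F)=o(r^k)$ for $\cH^k$-a.e.\ $p\in F$, see \cite[2.10.19]{Fe}. Differentiating $\mu|_F$ with respect to $\cH^k|_F$, we find that $\mu$ has $k$-density.

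We next use Pansu's theorem for Lipschitz maps defined on measurable sets \cite{Mag}. For a.e.\ $x\in C$ there is a homomorphism $L:\R^k\to\G$, commuting with the dilations, such that
$$d\big(g(x)^{-1}g(y),L(y-x)\big)=o(|y-x|)\qquad\text{as }y\to x\text{ in }C.$$
Since $\delta_2L(v)=L(2v)=L(v)^2$, the map $L$ takes values in $V_1$. The function $\|\cdot\|-|\Pi(\cdot)|$ is $2$-Lipschitz and vanishes on $V_1$. Hence, for $\mu$-a.e.\ $p\in F$, we have $N(p,q)=o(d(p,q))$ as $q\to p$ in $F$. As $N\le d$ everywhere, it follows that
\begin{equation}\label{onepoint}
\lim_{r\to0}r^{-k-1}\int_{B(p,r)}N(p,q)\,d\mu(q)=0\qquad\text{for $\mu$-a.e.\ }p.
\end{equation}
So the integral of $K(p^{-1}q)$ over the annulus $r/2<d(p,q)\le r$ tends to zero with $r$. Summing over dyadic annuli gives $T_\ve\mu(p)=o(\log(1/\ve))$.

(ii)$\Rightarrow$(iii). Following \cite{CLZ}, we test against an indicator function. Suppose that $\liminf_{r\to0}\cE(p,r)\ge\eta_0$ on a set of positive measure. This set contains a compact set $E$ of positive measure such that $\mu(B(p,r))\asymp r^s$ uniformly for $p\in E$ and $r\le1$. For $\ve<1/2$ we have $T_\ve\mu\lesssim\log(1/\ve)$ on $E$. So dominated convergence gives
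\begin{equation}\label{test}
\int_ET_\ve\mu\,d\mu=o(\log(1/\ve)).
\end{equation}

Choose $r_1\le1/2$ and a compact set $E'\subset E$ of positive measure such that, for $p\in E'$ and $r\le r_1$,
$$\cE(p,r)\ge\frac{\eta_0}2\qquad\text{and}\qquad\mu(B(p,r)\stm E)\le\frac{\eta_0}{16}\mu(B(p,r)).$$
Since $N\le2r$ on $B(p,r)\times B(p,r)$, for such $p$ and $r$ we get
$$\iint_{(E\cap B(p,r))^2}N\,d\mu\,d\mu\ge\frac{\eta_0}4\,r\mu(B(p,r))^2\gtrsim r^{2s+1}.$$
We integrate this over $p\in E'$ and over $r\in(\ve,r_1)$ against $r^{-2s-2}\,dr$. For $q,q'\in E$, the set of $p$ with $q,q'\in B(p,r)$ has measure $\lesssim r^s$, and it is empty unless $r\ge d(q,q')/2$. Hence
$$\log\frac{r_1}\ve\lesssim\iint_{\{q,q'\in E:\ d(q,q')\le1\}}\frac{N(q,q')}{\max\{\ve,d(q,q')\}^{s+1}}\,d\mu(q')\,d\mu(q)\lesssim1+\int_ET_\ve\mu\,d\mu.$$
This contradicts \eqref{test}.
\end{proof}

\section{Non-horizontal subgroups as the only obstruction}\label{sec:dich}

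We will use three known facts. The first two are the standard properties of tangent measures of a measure $\mu$ with $k$-density; see \cite{M2}, and also \cite{CT} and \cite[Section 2]{Me1}. They hold at $\mu$-a.e.\ $p$. The third is the blow-up theorem of Magnani and Vittone \cite{MV}, applied at a point of maximal degree.
\begin{enumerate}[label=(T\arabic*)]
\item Tangent measures at $p$ exist. Each of them, say $\nu$, has the identity in its support and is \emph{$k$-uniform}: there is $c>0$ with $\nu(B(q,r))=cr^k$ for all $q\in\supp\nu$ and $r>0$.
\item If $\nu$ is a tangent measure of $\mu$ at $p$, then so is every tangent measure of $\nu$ at a point of $\supp\nu$.
\item Every smooth submanifold $M\subset\G$ contains a point $q$ such that $\delta_{1/r}(q^{-1}M)$ converges as $r\to0$, locally in the Hausdorff sense, to a homogeneous subgroup.
\end{enumerate}

The next lemma is essentially contained in \cite{KP,CT}. We include the short proof.

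\begin{lem}\label{analytic}
Suppose that $\|\cdot\|^a$ is a polynomial for some $a\in\N$, and let $\nu$ be a $k$-uniform measure with the identity in its support. Then some homogeneous subgroup is tangent to $\nu$ at some point of $S:=\supp\nu$.
\end{lem}

\begin{proof}
For $\lambda>0$ let
$$\Phi_\lambda(q)=\int e^{-\lambda\|q^{-1}q'\|^a}\,d\nu(q')-\int e^{-\lambda\|q'\|^a}\,d\nu(q').$$
For complex $q$ in a bounded set, the polynomial $\|q^{-1}q'\|^a$ equals $\|q'\|^a+O(1+\|q'\|^{a-1})$. Hence $\Phi_\lambda$ is real analytic. It vanishes on $S$ by uniformity. If $q\notin S$, the first integral decays exponentially as $\lambda\to\infty$, while the second is a positive multiple of $\lambda^{-k/a}$. So $S$ is the common zero set of the functions $\Phi_\lambda$.

Consider all open sets $O$ and connected analytic submanifolds $M\subset O$ with $\emptyset\ne S\cap O\subset M$, and choose a pair for which $\dim M$ is least. Suppose that some $\Phi_\lambda$ does not vanish identically on $M$. Then $\Phi_\lambda|_M$ vanishes to finite order at each point. So, in a chart around a point of $S$, some derivative of $\Phi_\lambda|_M$, possibly of order zero, vanishes on $S$ and has nonzero gradient at a point of $S$. Near that point its zero set is a submanifold of smaller dimension which contains $S$, a contradiction. Therefore $S\cap O=M$.

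Let $q\in M$ and the subgroup $H$ be given by (T3), and let $\nu'$ be a tangent measure of $\nu$ at $q$. By uniformity, the supports of the blow-ups converge to $\supp\nu'$. So $\nu'$ is $k$-uniform and its support is $H$. Uniformly distributed measures on $H$ are unique up to a constant \cite[Theorem 3.4]{M1}, so $\nu'$ is a Haar measure of $H$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dich}]
Let
$$R=\{p\in\supp\mu:\ \liminf_{r\to0}\cE_\Pi(p,r)<\eta_0\}.$$
At a density point of $R$, replacing $\mu$ by $\mu|_R$ changes neither the densities nor this lower limit. Hence $\mu|_R$ is $k$-rectifiable by Theorem \ref{main}.

Let $p\notin R$ be a point where the density is positive and finite and where (T1) and (T2) hold. Suppose that the blow-ups along some $r_i\to0$ converge to a measure supported in a horizontal subgroup $H$. Since $N_\Pi=0$ on $H\times H$, we get $\cE_\Pi(p,r_i)\to0$, contrary to $p\notin R$. So no tangent measure at $p$ is supported in a horizontal subgroup. On the other hand, by (T1), Lemma \ref{analytic} and (T2), some homogeneous subgroup is tangent to $\mu$ at $p$. This subgroup must be non-horizontal. We have proved the first assertion, and with it the ``if'' part of the second.

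Conversely, let $\mu$ be $k$-rectifiable. By \eqref{onepoint}, at almost every point all tangent measures are supported in $\{q:\|q\|=|\Pi(q)|\}$. This set contains no non-horizontal homogeneous subgroup. Indeed, if such a subgroup contains $h\notin V_1$, then it contains $q=\delta_2(h)h^{-2}$, for which $\Pi(q)=0$ and $\|q\|>0$.
\end{proof}

\end{document}
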